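\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PO{{\mathbf{CP}}^{1}}
\def\OO{\mathcal{O}}
\def\Sig{\Sigma}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\x{\times}
\def\id{\mathrm{id}}

\begin{document}

\title[Symplectomorphic simply connected surfaces]{Families of simply connected complex surfaces with the same canonical symplectic structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1988, encouraged by the early successes of gauge theory, Friedman and Morgan \cite{FM} speculated that diffeomorphic algebraic surfaces ought to be deformation equivalent. Counterexamples were eventually found by Manetti \cite{Ma}, Kharlamov and Kulikov \cite{KK}, and Catanese \cite{Ca2}. Two ways of rescuing the speculation suggest themselves. One is to consider only simply connected surfaces. The other is to ask more of the diffeomorphism. A surface with ample canonical class $K$ carries a K\"ahler form in the class $K$, and by Moser's theorem the resulting {\bf canonical symplectic structure} depends only on the deformation class of the surface. Neither restriction is enough by itself. It has remained open whether the two together suffice, that is, whether a simply connected surface of general type is determined up to deformation by its canonical symplectic structure. In this paper we show that it is not. For every $h$ there are $h$ simply connected surfaces with ample canonical class which are canonically symplectomorphic, and no two of which are deformation equivalent (Theorem~\ref{main}).

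Two earlier families come close. Catanese \cite{Ca3} proved that Manetti's surfaces are canonically symplectomorphic, using their common degenerations to surfaces with quotient singularities. These surfaces are not simply connected. Catanese and Wajnryb \cite{CW} studied the simply connected {\bf $abc$-surfaces}
\[ z^2=f(x,y),\qquad w^2=g(x,y), \]
where $f$ and $g$ have bidegrees $(2a,2b)$ and $(2c,2b)$ on $\PO\x\PO$. They showed that, with $b$ and $a+c$ fixed, one obtains diffeomorphic surfaces in arbitrarily many deformation classes. Their diffeomorphisms come from isomorphisms of Lefschetz fibrations. Such an isomorphism identifies symplectic forms once a large multiple of an area form on the base has been added, and this takes one out of the canonical class. Whether these surfaces are canonically symplectomorphic was left open. Catanese, L\"onne, and Wajnryb \cite{CLW} later distinguished them by the braid monodromy of their perturbed maps to $\PO\x\PO$, and suggested that the answer might be negative.

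We shall see that the answer is positive. In fact, two $abc$-surfaces with ample canonical class are canonically symplectomorphic if and only if they have the same Chern numbers (Theorem~\ref{class}). For the statement about deformation classes we rely on \cite{CW}.

Our starting point is the twisted fiber sum, as used by Fintushel and Stern \cite{FS} in producing families with the same Seiberg-Witten invariants. They take holomorphic fibrations given by branched covers, glue them along a fiber by a diffeomorphism, and identify the result by its monodromy. They also keep track of the rim tori which a fiber sum creates. We carry out such an identification without ever changing the cohomology class of the symplectic form. The description of $abc$-surfaces as smooth twisted fiber sums is due to Catanese and Wajnryb, as is the fact that the twist lies in the monodromy group. We include a short proof of the latter. The principle that such a twist can be undone smoothly is Auroux's \cite{Au}. To undo it symplectically, we realize the monodromy by Hamiltonian isotopies of one summand. What remains is a change of the symplectic class in the direction of the rim tori, and comparison with the canonical class shows that this change is zero.

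\section{Twisted fiber sums}

Fix a closed connected surface $F$ with an area form $\omega_F$, and give $F\x\CC$ the product symplectic form. A {\bf marking} of a closed symplectic $4$-manifold $Z$ is a germ along $F\x 0$ of a symplectic embedding $j_Z:F\x\CC\to Z$. It determines a symplectic surface in $Z$ and a framing of its normal bundle.

Let $Z$ and $W$ be marked, and let $\vp$ be an area-preserving diffeomorphism of $F$. Delete the marked surfaces and insert a neck $F\x S^1\x(-\delta,\delta)$, with the form $\omega_F+ds\wedge d\theta$, by identifying $(q,\theta,s)$ with
\[ j_Z(\vp(q),\sqrt{2s}\,e^{i\theta})\ \text{ if } s>0,\qquad
   j_W(q,\sqrt{-2s}\,e^{-i\theta})\ \text{ if } s<0 .\]
We obtain a closed symplectic manifold $Z\#_\vp W$, which does not depend on the small number $\delta$. This is the symplectic sum of \cite{G,MW}, normalized so that no volume is lost. We write $K$ for its canonical class and $\Sig$ for the class dual to a copy of $F$ in the neck. The symbol $\cong$ will denote a symplectomorphism preserving $\Sig$, and $\sim$ will denote smooth isotopy of diffeomorphisms of $F$.

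A {\bf $\psi$-equivalence} from $(Z_0,j_0)$ to $(Z_1,j_1)$ is a symplectomorphism $\Phi$ such that $\Phi\circ j_0=j_1\circ(\psi\x\id)$ as germs. Directly from the definition, a $\psi$-equivalence $Z_0\to Z_1$ or $W_0\to W_1$ gives, respectively,
\begin{equation}\label{move}
Z_0\#_\vp W\cong Z_1\#_{\psi\vp}W,\qquad Z\#_\vp W_0\cong Z\#_{\vp\psi^{-1}}W_1 .
\end{equation}
Our supply of equivalences comes from the following form of symplectic isotopy extension.

\begin{lem}\label{family}
Let $(Z_t,\omega_t)$, $0\le t\le1$, be a smooth family of closed symplectic $4$-manifolds with $[\omega_t]$ constant, and let $F_t\subset Z_t$ be a smooth family of framed symplectic surfaces. Suppose that the markings $j_0$ and $j_1$ give $F_0$ and $F_1$, with these framings up to homotopy. Then there is a $\psi$-equivalence $Z_0\to Z_1$, where $\psi$ represents the mapping class obtained by carrying $F_0$ to $F_1$ along the family.
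\end{lem}

\begin{proof}
By Moser's theorem we may assume that $(Z_t,\omega_t)=(Z,\omega)$ is fixed. Starting with $j_0|_{F\x0}$, parametrize the $F_t$ by embeddings whose velocity $v_t$ is $\omega$-orthogonal to $F_t$. Since $\iota_{v_t}\omega$ vanishes on $TF_t$, there are functions $H_t$, zero on $F_t$, with $dH_t=\iota_{v_t}\omega$ along $F_t$. Their Hamiltonian flow $\Phi_t$ extends the isotopy. Define $\psi$ by $\Phi_1j_0(q,0)=j_1(\psi(q),0)$. The symplectic germ
\[ \Psi=(j_1\circ(\psi\x\id))^{-1}\circ\Phi_1\circ j_0 \]
fixes $F\x0$ pointwise. By the assumption on framings, its normal derivative $F\to SL_2(\RR)$ is nullhomotopic.

We claim that $\Psi$ can be joined to the identity through symplectic germs fixing $F\x0$. A nullhomotopy of the normal derivative is generated by Hamiltonians which are quadratic on each $\{q\}\x\CC$; so we may assume that $d\Psi=\id$ along $F\x0$. In a Weinstein neighborhood of the diagonal, the graph of $\Psi$ is then the graph of a closed $1$-form which vanishes, together with its first derivatives, along $F\x 0$. Scaling this form to zero gives the required path.

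The symplectic vector fields generating this path vanish on $F\x0$, and so they are Hamiltonian near it. Cutting off their Hamiltonians extends $\Psi$ to a symplectomorphism supported in a small neighborhood of $F\x 0$. Composing $\Phi_1$ with the inverse of the corresponding symplectomorphism of $Z$ gives the equivalence.
\end{proof}

Isotopic gluing maps need not give symplectomorphic sums, since an isotopy can change the symplectic class by a combination of rim tori. The next lemma excludes this in the situation that we need. Its hypothesis plays the role of the monotonicity condition in \cite{Se}.

\begin{lem}\label{flux}
Let $\vp_0\sim\vp_1$. Suppose that there are real numbers $u,v$ such that the symplectic class is $uK+v\Sig$ on both $Z\#_{\vp_0}W$ and $Z\#_{\vp_1}W$. Then $Z\#_{\vp_0}W\cong Z\#_{\vp_1}W$.
\end{lem}

\begin{proof}
By Moser's theorem there is an area-preserving isotopy $\psi_r$, $0\le r\le 1$, from the identity to $\vp_1^{-1}\vp_0$. Let $A(r)\in H^1(F;\RR)$ be its flux up to time $r$, and put $A=A(1)$. Compose $\psi_r$ with the time-one flow of the symplectic vector field dual to the harmonic representative of $rA-A(r)$. This does not change the ends of the isotopy, and by the additivity of flux \cite{MS} it arranges that $A(r)=rA$. Thus, if $V_r$ generates the isotopy, the closed $1$-forms $\nu_r=\psi_r^*(\iota_{V_r}\omega_F)$ all represent $A$.

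Let $\kappa(s)$ equal $0$ near $-\delta$ and $1$ near $\delta$. On $Z\#_{\vp_0}W$, define $\omega_t$ by replacing the form on the neck with its pullback under
\[ (q,\theta,s)\mapsto(\psi_{t\kappa(s)}(q),\theta,s). \]
Nothing changes near the ends of the neck; so each $\omega_t$ is symplectic. With the form $\omega_1$ the manifold is $Z\#_{\vp_1}W$, by an identification which preserves $\Sig$. We have
\[ \omega_t-\omega_0=t\kappa'(s)\,ds\wedge\nu_{t\kappa(s)} .\]
Integration over $s$ identifies the compactly supported $H^2$ of the neck with $H^1(F\x S^1;\RR)$, and it takes the class of this form to $tA$. Hence $[\omega_t]$ is an affine function of $t$. The canonical class does not vary along a path of symplectic forms; so the hypothesis says that $[\omega_0]=[\omega_1]$. Therefore $[\omega_t]$ is constant, and Moser's theorem applies.
\end{proof}

\section{The construction}

Fix $b\ge2$, and let $a,c\ge0$. Let $f$ and $g$ be sections of $\OO(2a,2b)$ and $\OO(2c,2b)$ over $\PO\x\PO$, written as polynomials in affine coordinates $x,y$. The surface
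\[ X=\{z^2=f,\ w^2=g\}\subset\OO(a,b)\oplus\OO(c,b) \]
is smooth exactly when the curves $f=0$ and $g=0$ are smooth and transverse. We then say that $X$ has {\bf type} $(a,b,c)$. For $a,c\ge1$ these are the $abc$-surfaces, and they are simply connected \cite{Ca1,CW}. Let $\Sig$ and $H$ be the classes dual to the fibers of $x$ and $y$. Then $\Sig\cdot H=4$ and
\begin{equation}\label{K}
K=(a+c-2)\,\Sig+(2b-2)\,H .
\end{equation}

For $\lambda,\mu>0$ the class $\lambda\Sig+\mu H$ is K\"ahler. Indeed, choose Hermitian metrics on the two line bundles, and add a small positive multiple of $i\partial\bar\partial(|z|^2+|w|^2)$ to the pullback of a K\"ahler form on the base. The result is positive on any given compact subset of the total space. The pairs $(f,g)$ of a given type form a connected set, and the symplectic forms in a given class which tame a complex structure form a convex set. So the type and the class determine $X$ as a symplectic manifold.

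We now choose the surface $F$ of \S2. Put $P(y)=\prod_{j=1}^{2b}(y-j)$ and
\[ F=\{z^2=P(y),\ w^2=P(-y)\}. \]
This is a smooth curve of genus $4b-3$. It has an automorphism of order four,
\[ \tau(y,z,w)=(-y,w,-z). \]
Fix $\mu>0$ and a $\tau$-invariant area form $\omega_F$ of total area $4\mu$.

Call a surface of type $(a,b,c)$ {\bf based} if $f(0,y)=P(y)$ and $g(0,y)=P(-y)$, so that its fiber over $x=0$ is $F$. The based surfaces of a given type form a Zariski open subset of an affine space, nonempty by Bertini's theorem. An {\bf admissible structure} of weight $\lambda>0$ on a based surface consists of:
\begin{enumerate}
\item a symplectic form in the class $\lambda\Sig+\mu H$ which tames the complex structure;
\item a marking which takes $F\x0$ onto the fiber $F$ by a map isotopic to the identity, and whose framing is homotopic to the one given by $dx$.
\end{enumerate}
Such structures exist by Moser's theorem and the symplectic neighborhood theorem.

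\begin{lem}\label{adm}
Any two based surfaces of the same type, with admissible structures of the same weight, are $\psi$-equivalent for some $\psi\sim\id$.
\end{lem}

\begin{proof}
Join them by a path of based surfaces, and restrict an ambient K\"ahler form to these surfaces. At the two ends, join this form linearly to the given ones. Apply Lemma~\ref{family} to the fibers over $x=0$, framed by $dx$.
\end{proof}

Next we must know that the symplectic sum of two based surfaces is again one of our K\"ahler surfaces, in the expected class.

\begin{prop}\label{sum}
Let $Z$ and $W$ be based surfaces of types $(a_1,b,c_1)$ and $(a_2,b,c_2)$, with admissible structures of weights $\lambda_1$ and $\lambda_2$. Let $X$ have type $(a_1+a_2,b,c_1+c_2)$, with a K\"ahler form in the class $(\lambda_1+\lambda_2)\Sig+\mu H$. Then $X\cong Z\#_\vp W$ for some $\vp\sim\id$.
\end{prop}

\begin{proof}
By Lemma~\ref{adm} and \eqref{move}, we are free to choose the admissible structures. Let $(f_1,g_1)$ and $(f_2,g_2)$ define $Z$ and $W$. Over $(\PO)^3$, with coordinates $x,x',y$, consider the threefold
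\begin{align*}
z^2&=f_1(x,y)+f_2(x',y)-P(y),\\
w^2&=g_1(x,y)+g_2(x',y)-P(-y)
\end{align*}
in $\OO(a_1,a_2,b)\oplus\OO(c_1,c_2,b)$, and let $p$ be its projection to the coordinates $(x,x')$. Then $p^{-1}\{x'=0\}=Z$ and $p^{-1}\{x=0\}=W$. Since these are smooth Cartier divisors, the threefold is smooth near $Z\cup W$. Moreover, $p$ is a submersion along $F=p^{-1}(0,0)$. For small $\ve>0$, the curve $C_\ve=\{xx'=\ve\}$ is a smooth rational curve of bidegree $(1,1)$, and $p$ is transverse to it. Hence $p^{-1}(C_\ve)$ has the same type as $X$, and we may take it to be $X$.

As above, a neighborhood of $Z\cup W$ carries a K\"ahler form $\Omega$ whose class is pulled back from the class $(\lambda_1,\lambda_2,\mu)$ on $(\PO)^3$. We first make this form a product near $F$. Parametrize $F$ by a diffeomorphism, isotopic to the identity, which pulls $\Omega$ back to $\omega_F$. Use radial parallel transport along the $\Omega$-orthogonal complements of the fibers to identify the preimage of a small ball $B\subset\CC^2$ with $F\x B$. Along $F\x0$ the complex structure respects the product splitting. So the product form $\Omega_0=\omega_F+\omega_{\rm std}$ tames it on $F\x\overline B$, if $B$ is small enough.

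The closed form $\Omega_0-\Omega$ pulls back to zero on $F\x0$. The radial homotopy therefore gives $\Omega_0-\Omega=d\alpha$ with $|\alpha|\le Mr$, where $r$ is the radius in $B$ and $M$ is a constant. For any $\eta>0$ there is a cutoff function $0\le\kappa(r)\le 1$, supported in $B$ and equal to $1$ near $0$, with $|\kappa'|\le\eta/r$. Put
\[ \Omega'=\Omega+d(\kappa\alpha)=(1-\kappa)\,\Omega+\kappa\,\Omega_0+d\kappa\wedge\alpha .\]
The last term has norm at most $M\eta$. So for small $\eta$ the form $\Omega'$ tames the complex structure. It is cohomologous to $\Omega$, and it equals $\Omega_0$ over a neighborhood of a closed ball $B'$ of some radius $R$. Together with the product coordinates, it gives admissible structures on $Z$ and $W$. By convexity, we may also use it as the symplectic form on $X$.

Let $\beta$ be a cutoff function supported in the interior of $B'$ and equal to $1$ near the origin. Consider the real surfaces
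\[ C_{\ve,t}=\{xx'=\ve(1-t+t\beta)\},\qquad 0\le t\le1 .\]
Outside the support of $d\beta$ they are smooth holomorphic curves. On that support, as $\ve\to0$, they converge in $C^1$ to the smooth part of $\{xx'=0\}$, uniformly in $t$. So they are $\omega_{\rm std}$-symplectic there when $\ve$ is small. It follows that the $p^{-1}(C_{\ve,t})$ form an isotopy of closed $\Omega'$-symplectic submanifolds. Thus $X$ is symplectomorphic to $p^{-1}(C_{\ve,1})$, preserving the class of a fiber.

Outside $F\x B'$ this last manifold agrees with $Z\cup W$. Inside, it is the symplectic product of $F$ with the annulus $C_{\ve,1}\cap B'$. Near its boundary the annulus agrees with the two coordinate disks; so by Stokes' theorem its area is $2\pi R^2$. This is also the area of $S^1\x[-R^2/2,R^2/2]$. Hence the identifications near the boundary which define $Z\#_{\id}W$ extend to an area-preserving diffeomorphism of annuli, and $X\cong Z\#_{\id}W$.
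\end{proof}

Now let $a,c\ge1$ and $\lambda>0$. Take based surfaces $Z$ of type $(2,b,1)$ and $W$ of type $(a-1,b,c-1)$, each with an admissible structure of weight $\lambda/2$. If $Z$ is defined by $(f,g)$, then $T(x,y,z,w)=(x,-y,w,-z)$ maps it biholomorphically onto
\[ Z'=\{z^2=g(x,-y),\ w^2=f(x,-y)\}. \]
This is a based surface of type $(1,b,2)$, and $T$ restricts to $\tau$ on $F$. Give $Z'$ the transported symplectic form and the marking $T\circ j_Z\circ(\tau^{-1}\x\id)$. This structure is admissible, and $T^{-1}$ is a $\tau^{-1}$-equivalence from $Z'$ to $Z$. Applying Proposition~\ref{sum} to $(Z,W)$ and to $(Z',W)$, and then using \eqref{move}, we obtain:

\begin{prop}\label{twist}
Let $X$ and $X'$ have types $(a+1,b,c)$ and $(a,b,c+1)$, with K\"ahler forms in the class $\lambda\Sig+\mu H$. Then
\[ X\cong Z\#_{\vp}W,\qquad X'\cong Z\#_{\vp'}W, \]
where $\vp\sim\id$ and $\vp'\sim\tau^{-1}$.\qed
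\end{prop}

\section{How to untwist the fiber sum}

We begin by describing some curves on $F$. The map $y:F\to\PO$ has degree four, and there are two ramification points over each of $\pm1,\dots,\pm2b$. The preimage of $[-1,1]$ is a single circle $\sigma$. It passes in cyclic order through the four points
\[ v_1=(1,0,w_0),\quad v_2=\tau v_1,\quad v_3=\tau^2v_1,\quad v_4=\tau^3v_1, \]
where $w_0^2=P(-1)$. Put $n=2b-1$. For $1\le j\le n$, each of the segments $[j,j+1]$ and $[-j-1,-j]$ has two disjoint circles as its preimage. These circles form four disjoint chains
\[ \alpha_{k,1},\dots,\alpha_{k,n},\qquad k=1,\dots,4. \]
Consecutive curves in a chain meet once transversely, $\alpha_{k,1}$ meets $\sigma$ transversely at $v_k$, and there are no other intersections. Let $\Gamma$ be the subgroup of the mapping class group of $F$ generated by the Dehn twists about $\sigma$ and the $\alpha_{k,j}$.

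\begin{lem}\label{extend}
Let $Z$ be a based surface of type $(2,b,1)$ with an admissible structure. Every element of $\Gamma$ has a representative $\psi$ for which there is a $\psi$-equivalence from $Z$ to itself.
\end{lem}

\begin{proof}
The mapping classes with this property form a group. By Lemma~\ref{adm}, this group is the same for all $Z$ and all admissible structures of the given weight. So we may treat each generating curve $\gamma$ with a different $Z$.

Start with $f=P(y)$ and $g=P(-y)$. If $\gamma$ lies over $[j,j+1]$, replace the factor $(y-j)(y-j-1)$ of $f$ by $(y-j)(y-j-1)+x/4$. If it lies over a negative segment, make the corresponding change in $g$. If $\gamma=\sigma$, replace the factor $y-1$ of $f$ by $y-1+x$, and the factor $-y-1$ of $g$ by $-y-1+x$. In each case, as $x$ goes from $0$ to $1$, two branch points move together along the segment under $\gamma$ while the others stay fixed. Over a neighborhood of $[0,1]$ the total space is smooth. The function $x$ has one or two critical points there, they are nondegenerate and lie over $x=1$, and $\gamma$ is the vanishing cycle of one of them. After a small perturbation of $(f,g)$ we obtain a smooth based surface $Z$ of type $(2,b,1)$, in which $\gamma$ is still the vanishing cycle of a nondegenerate critical point $q$.

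Give $Z$ an admissible structure. Let $\beta$ be a cutoff function equal to $1$ near $q$, supported in a small ball which misses $F$ and the other critical points. For small generic $\ve\in\CC$, the map $\pi=x+\ve\beta$ has the same critical points as $x$, and $q$ is the only one in its fiber. The regular fibers of $\pi$ are symplectic. Indeed, they are holomorphic off the support of $d\beta$, and on that support their tangent planes are close to the complex lines $\ker dx$. Take a loop in $\CC$ which follows the vanishing path from $0$, encircles only the critical value $\pi(q)$, and returns. The fibers over this loop are framed by $d\pi$, and their monodromy is the Dehn twist about $\gamma$. Now apply Lemma~\ref{family} to the constant family $Z_t=Z$.
\end{proof}

Catanese and Wajnryb \cite{CW} express an automorphism of $F$ which exchanges $z$ and $w$ as an explicit product of these Dehn twists. We need only the existence of such an expression, and this can be seen on a sphere with six marked points.

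\begin{lem}\label{tau}
The mapping class of $\tau$ lies in $\Gamma$.
\end{lem}

\begin{proof}
Let $\rho(y,z,w)=(-y,w,z)$. Then $\rho^2=\tau^4=1$ and $\rho\tau\rho=\tau^{-1}$. The involution $\rho$ exchanges $v_1$ with $v_2$, and $v_3$ with $v_4$. The dihedral group $D=\langle\tau,\rho\rangle$ permutes our curves; so it normalizes $\Gamma$.

Let $A$ be an annular neighborhood of $\sigma$, and let $Q_k$ be a regular neighborhood of $\alpha_{k,2}\cup\dots\cup\alpha_{k,n}$. This chain has even length $2b-2$; so $Q_k$ has genus $b-1$ and one boundary circle. Remove the interiors of $A$ and the four $Q_k$, and collapse each of the six boundary circles to a point. The result is connected and has Euler number $(8-8b)-4(3-2b)+6=2$. So it is a sphere $S$, with two marked points $0,\infty$ coming from $A$, and a marked point $p_k$ coming from each $Q_k$. The curve $\alpha_{k,1}$ becomes an arc from $0$ through $p_k$ to $\infty$.

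Identify $S$ with the Riemann sphere so that $p_k=i^k$ and these arcs are rays. The maps induced by $\tau$ and $\rho$ are determined up to isotopy by their action on the rays, and they are
\[ \bar\tau(\zeta)=i\zeta,\qquad \bar\rho(\zeta)=-i/\zeta .\]
Write $h_k$ for the half-twist along the arc of the unit circle from $p_k$ to $p_{k+1}$, with indices mod $4$.

Let $\Lambda$ be the group of mapping classes of $F$ which preserve $\sigma$ and permute the curves $\alpha_{k,j}$, $j\ge2$. It contains $D$, and it maps to the mapping class group of the marked sphere. We claim that the kernel lies in $\Gamma$. An element of the kernel can be supported in $A$ and the $Q_k$. On $A$ it is a power of the twist about $\sigma$. On $Q_k$ it preserves the chain. By the Alexander method \cite{FMa} it is determined there, up to boundary twists, by its action on the oriented curves of the chain. There are at most four such actions: the order of the chain is kept or reversed, and the orientation of one curve determines the others. Let $\Delta_k\in\Gamma$ be the image of the Garside half-twist under the homomorphism taking the braid generators to the twists about this chain. Then $\Delta_k$ reverses the chain, $\Delta_k^2$ reverses the orientation of each curve, and $\Delta_k^4$ is the boundary twist. So our element is a power of $\Delta_k$ on $Q_k$, and the claim follows. If $\bar\Gamma$ denotes the image of $\Gamma\cap\Lambda$, it now suffices to show that $\bar\tau\in\bar\Gamma$.

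Let $N$ be a regular neighborhood, containing $Q_1$, $A$, and $Q_2$, of the chain
\[ \alpha_{1,n},\dots,\alpha_{1,1},\ \sigma,\ \alpha_{2,1},\dots,\alpha_{2,n}. \]
It is a double cover of a disk, branched at $2n+2$ points on a line, and the curves lie over the segments between consecutive points. The generators of the braid group lift to the twists about these curves; so every braid lifts to an element of $\Gamma$. The subsurfaces $Q_1$, $A$, $Q_2$ lie over three subdisks, which contain the first $n$, the middle two, and the last $n$ branch points.

In $S$, the surface $N$ becomes an annular neighborhood of the circle $R$ formed by the first two rays and the poles. This annulus double covers the disk in which the three subdisks have been collapsed to points $m_1,m,m_2$. The cover is branched at $m_1$ and $m_2$, whose preimages are $p_1$ and $p_2$. The poles lie over $m$, and $R$ lies over the segment from $m_1$ through $m$ to $m_2$. One side of $R$ is a lune $L$ with no marked points in its interior.

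We use two half-twists exchanging $m_1$ and $m_2$. The first rotates a neighborhood of the segment about $m$. The second is along an arc which passes just to one side of $m$. Both come from braids which permute the three subdisks together with the segments inside them; so their lifts lie in $\bar\Gamma$. In each case the lift turns the circle over the arc through a half turn, and makes half a Dehn twist in a collar on either side.

For the first half-twist the circle is $R$. After an isotopy the lift agrees with $\bar\rho$ on $L$. On the complementary disk, $\bar\rho$ is a half turn exchanging $p_3$ and $p_4$, whereas the lift is the identity outside a collar. Thus
\begin{equation}\label{one}
h_3^{\pm1}\,\bar\rho\in\bar\Gamma
\end{equation}
for some choice of sign.

For the second, the circle is obtained by pushing $R$ off the poles. The deck transformation exchanges the poles and exchanges the two sides of $R$. So the circle is pushed into $L$ at one pole and out of $L$ at the other. It therefore passes through $p_1$ and $p_2$ and bounds a disk whose only interior marked point is a pole. The lift turns this disk through a half turn. Up to inversion, it is given by the following motion. The point $p_1$ moves to $p_2$ along the unit circle, while $p_2$ travels on counterclockwise to $p_1$, passing $p_3$ and $p_4$ on the same side. Equivalently, we may first move all four points forward one step, and then let the traveling point overtake the next two. Hence, for $\epsilon=1$ or $-1$,
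\begin{equation}\label{two}
h_4^{\epsilon}\,h_3^{\epsilon}\,\bar\tau\in\bar\Gamma .
\end{equation}

The image $\bar D$ of $D$ normalizes $\bar\Gamma$; so we can compute in $\bar\Gamma\bar D/\bar\Gamma$. There \eqref{one} gives $h_3=\bar\rho$, and so $h_4=\bar\tau h_3\bar\tau^{-1}=\bar\tau\bar\rho\bar\tau^{-1}$. Both have square $1$. Then \eqref{two} becomes
\[ 1=\bar\tau\,\bar\rho\,\bar\tau^{-1}\bar\rho\,\bar\tau=\bar\tau^3 .\]
Since $\bar\tau^4=1$, it follows that $\bar\tau\in\bar\Gamma$.
\end{proof}

The twist in Proposition~\ref{twist} can now be removed.

\begin{thm}\label{symp}
Let $b\ge2$, and let $a,c,a',c'$ be positive integers with $a+c=a'+c'$. For any $\lambda,\mu>0$, surfaces of types $(a,b,c)$ and $(a',b,c')$, with K\"ahler forms in the class $\lambda\Sig+\mu H$, are symplectomorphic. In particular, if $a+c\ge3$ they are canonically symplectomorphic.
\end{thm}

\begin{proof}
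By induction it suffices to compare the surfaces $X$ and $X'$ of Proposition~\ref{twist}. Lemmas~\ref{extend} and~\ref{tau} give a $\psi$-equivalence from $Z$ to itself with $\psi\sim\tau^{-1}$. By \eqref{move},
\[ X\cong Z\#_{\psi\vp}W,\qquad X'\cong Z\#_{\vp'}W,\qquad \psi\vp\sim\vp' .\]
By \eqref{K}, both surfaces have $K=m\Sig+(2b-2)H$ with the same integer $m$. So on both the symplectic class is $uK+v\Sig$, where $u=\mu/(2b-2)$ and $v=\lambda-mu$. Our symplectomorphisms preserve $K$ and $\Sig$, and Lemma~\ref{flux} gives $X\cong X'$. For the last statement, take $\lambda\Sig+\mu H=K$.
\end{proof}

\section{Complex structures}

The canonical class of an $abc$-surface is ample exactly when the integers $k=a+c-2$ and $\ell=2b-2$ are positive. Its characteristic numbers are then $c_1^2=8k\ell$ and
\begin{align*}
\chi&=1+(a-1)(b-1)+(c-1)(b-1)+(a+c-1)(2b-1)\\
&=\tfrac32k\ell+k+\ell+2,
\end{align*}
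where $\chi$ is the holomorphic Euler characteristic. Together with Theorem~\ref{symp}, these formulas classify the canonical symplectic structures.

\begin{thm}\label{class}
Two $abc$-surfaces with ample canonical class are canonically symplectomorphic if and only if they have the same Chern numbers.
\end{thm}

\begin{proof}
Chern numbers are symplectic invariants. Conversely, they determine $k\ell$ and $k+\ell$, and hence the unordered pair $\{k,\ell\}$. Let the types be $(a,b,c)$ and $(a',b',c')$. If $(k',\ell')=(k,\ell)$, apply Theorem~\ref{symp}. Otherwise $(k',\ell')=(\ell,k)$, so that $a+c=2b'$ and $a'+c'=2b$. Theorem~\ref{symp} then lets us replace the two types by $(b',b,b')$ and $(b,b',b)$. These are the same family, with the factors of $\PO\x\PO$ interchanged.
\end{proof}

The classification up to deformation is much finer.

\begin{thm}[Catanese and Wajnryb \cite{CW}]\label{CW}
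Let $a,b,c,d$ be positive even integers with
\[ c-d\ge4,\qquad a\ge2c+1,\qquad b\ge c+2,\qquad a\ge b+2 .\]
Then surfaces of types $(a,b,c)$ and $(a+d,b,c-d)$ are not deformation equivalent.
\end{thm}

Given $h\ge2$, let $X_i$ be a surface of type
\[ (4h+6+2i,\ \ 2h+4,\ \ 2h+2-2i),\qquad i=0,\dots,h-1 .\]
These surfaces are simply connected and have ample canonical class. For $i<j$, Theorem~\ref{CW} applies to the type of $X_i$ with $d=2(j-i)$; so $X_i$ and $X_j$ are not deformation equivalent. Each family is closed under complex conjugation, and so $X_i$ is not deformation equivalent to the conjugate of $X_j$ either. By the theorem of Aubin and Yau \cite{A,Y}, each $X_i$ has a K\"ahler-Einstein form in the class $K$. We may use these forms in Theorem~\ref{symp}, and we conclude:

\begin{thm}\label{main}
For every $h\ge2$ there is a closed simply connected symplectic $4$-manifold $(X,\omega)$, with $[\omega]=K$ and $c_1^2=96(h+1)(2h+3)$, which carries $h$ compatible complex structures such that:
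\begin{enumerate}
\item each makes $X$ a surface of general type with ample canonical class, and makes $\omega$ a K\"ahler-Einstein form;
\item no two of these complex surfaces are deformation equivalent, even after conjugation.\qed
\end{enumerate}
\end{thm}

For example, when $h=2$ we get the surfaces of types $(14,8,6)$ and $(16,8,4)$, with $\chi=412$ and $c_1^2=2016$.

There is no conflict here with \cite{CLW}. The braid monodromy studied there is an invariant of a surface together with a degree four map to $\PO\x\PO$, and our symplectomorphisms are not required to respect these maps.

\end{document}
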